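# Bergman and Szegő kernels without logarithmic term: global rigidity in every dimension, and counterexamples in $\mathbb C^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ramadanov's conjecture on the logarithmic term of the Bergman kernel, in every dimension, for complete Reinhardt domains, for the larger class of complete quasi-circular Hartogs domains, and for sublevel sets of bihomogeneous polynomials. We prove the Lu–Tian conjecture on $\mathbb P^n$ for all projectively induced metrics, and for all metrics invariant under a circle fixing a hyperplane, in particular for toric metrics. No closeness to the ball or to the Fubini–Study metric is assumed. We also disprove the Szegő form of Ramadanov's conjecture, by explicit bounded domains in $\mathbb C^3$ with real-analytic boundary.

## 1. Introduction

Throughout, $\Omega\subset\mathbb C^{n+1}$, $n\ge1$, is a bounded strictly pseudoconvex domain with $C^\infty$ boundary, and $r$ is a defining function, positive in $\Omega$. By [F, BS], the Bergman kernel $K$, and the Szegő kernel $S$ of any smooth positive boundary measure, are given on the diagonal by
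$$K=\phi\, r^{-n-2}+\psi\log r,\qquad S=\tilde\phi\, r^{-n-1}+\tilde\psi\log r .$$
The coefficients are smooth on $\overline\Omega$, and $\phi,\tilde\phi>0$ on $\partial\Omega$. We call a kernel *log-free* if its logarithmic coefficient vanishes to infinite order on $\partial\Omega$.

For a function $f$ of $p$ complex variables, put
$$J[f]=(-1)^p\det\begin{pmatrix}f&f_{\bar j}\\ f_i&f_{i\bar j}\end{pmatrix}.$$
The *invariant Szegő kernel* is that of Fefferman's measure, which is $J[r]^{1/(n+2)}/|dr|$ times surface measure.

Three conjectures assert that log-free kernels are rigid.

* **(R)** (Ramadanov [R].) If $K$ is log-free, then $\partial\Omega$ is locally CR equivalent to the sphere.
* **(S)** The same holds for the invariant Szegő kernel; see [E, CE].
* **(LT)** (Lu–Tian [LT].) Let $\omega>0$ be the curvature of a smooth metric on $\mathcal O(1)\to\mathbb P^n$. Suppose the Szegő kernel of the dual circle bundle, with measure $\omega^n\wedge d\theta$, is log-free. Then $\omega$ is the Fubini–Study form up to an automorphism of $\mathbb P^n$.

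### Previous results

In $\mathbb C^2$, (R) is due to Burns and Graham [G] and Boutet de Monvel [B], and (S) to Hirachi–Komatsu–Nakazawa [HKN]. Complete Reinhardt domains in $\mathbb C^2$ were treated by Nakazawa [N], following Boichu–Cœuré [BC].

In higher dimensions, the rigidity theorems known to me are perturbative. Hirachi proved (R) for ellipsoids near the ball [H], and announced it for small perturbations of the ball (see [CE]). Lu and Tian proved (LT) for $n=1$, and for all $n$ near the Fubini–Study metric. Loi–Palmieri–Zuddas [LPZ] and Lu–Shi [LS] recently proved local rigidity on compact Hermitian symmetric spaces, for the Szegő and Bergman kernels respectively.

In the other direction, Engliš–Zhang [EZ] found non-spherical log-free circle bundles. Ebenfelt–Xiao–Xu [EXX1, EXX2] characterized log-free circle bundles by their Tian–Yau–Zelditch–Catlin coefficients and obtained examples over all compact locally homogeneous polarized manifolds. None of these non-spherical examples bounds a domain in Euclidean space. A counterexample to (R) in $\mathbb C^3$ with singular boundary appears in [EXX3].

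### New results

Call $\Omega\subset\mathbb C^n_z\times\mathbb C_t$ a *complete quasi-circular Hartogs domain* if there are positive integers $a_1,\dots,a_n$ such that
$$(z,t)\in\Omega,\quad |\lambda|,|\lambda'|\le1\quad\Longrightarrow\quad(\lambda^{a_1}z_1,\dots,\lambda^{a_n}z_n,\lambda't)\in\Omega .$$
This requires only a two-dimensional torus of symmetries, whatever $n$ is. Every complete Reinhardt domain qualifies.

**Theorem A.** *Suppose the Bergman kernel of $\Omega$ is log-free and that either*

1. *$\Omega=\{P(Z,\bar Z)<1\}$ for a real polynomial $P$ that is bihomogeneous of some bidegree $(d,d)$, or*
2. *$\Omega$ is a complete quasi-circular Hartogs domain.*

*Then a polynomial automorphism of $\mathbb C^{n+1}$ maps $\Omega$ onto the unit ball. It can be taken linear in case 1, and in case 2 if all $a_i=1$.*

**Theorem B.** *Conjecture* (LT) *holds for every $n$ if either*

1. *some positive multiple of $\omega$ is induced by a holomorphic embedding into a projective space with its Fubini–Study metric, or*
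2. *$\omega$ is invariant under $[z:t]\mapsto[z:e^{i\theta}t]$ in some homogeneous coordinates $(z,t)\in\mathbb C^n\times\mathbb C$.*

The metrics in case 1 need not have any symmetry, and they are dense in the Kähler class [T, Z]. Case 2 contains all toric metrics.

**Theorem C.** *Conjecture* (S) *is false. More precisely:*

1. *For every $R>0$, the bounded Reinhardt domain*
$$\Omega_R=\Big\{z\in(\mathbb C^*)^3:\ \sum_{j=1}^3(\log|z_j|^2)^2<R^2\Big\}$$
*has real-analytic, strictly pseudoconvex, nowhere spherical boundary, and its invariant Szegő kernel is log-free.*
2. *There are bounded domains in $\mathbb C^3$ with the same properties whose boundary is simply connected.*
3. *In contrast, a complete Reinhardt domain of any dimension with log-free invariant Szegő kernel is a linear image of the ball.*

We do not settle (R) or (LT) in full generality. In particular, the density statement after Theorem B does not imply the general case.

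The proofs of rigidity rest on a duality that exchanges a weight with its Bergman kernel (Proposition 2.2). When the kernel is log-free, we show that the dual asymptotic identities hold exactly. They can then be continued to values of the tensor power at which they detect the global geometry.

## 2. A duality for Bergman expansions

Write $dv$ for $\pi^{-n}$ times Lebesgue measure on $\mathbb C^n$. Let $\varphi$ be smooth and strictly plurisubharmonic on an open set $U\subset\mathbb C^n$, and put $g=\det(\varphi_{i\bar j})$. A *symbol* is a formal series $f=\sum_{j\ge0}f_jk^{-j}$ with smooth real coefficients and $f_0>0$. Put $\check f(k)=f(-k)$.

For $x\in U$, let $A$ be the positive Hermitian matrix for which
$$\varphi(x+A\zeta)=2\operatorname{Re}q(\zeta)+|\zeta|^2+\varphi_3(\zeta),$$
where $q$ is a holomorphic polynomial of degree at most two and $\varphi_3=O(|\zeta|^3)$. Taylor expansion defines the following elements of $\mathbb C[\zeta,\bar\zeta][[\epsilon]]$:
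$$\Phi=\epsilon^{-2}\varphi_3(\epsilon\zeta),\qquad f_x=\sum_j\epsilon^{2j}f_j(x+\epsilon A\zeta).$$
Define two $\mathbb C[[\epsilon]]$-linear bijections from this ring onto the Weyl algebra $\mathbb C\langle\zeta,\partial\rangle[[\epsilon]]$ by
$$\mathsf N(\zeta^\alpha\bar\zeta^\beta)=\zeta^\alpha\partial^\beta,\qquad \mathsf T(\zeta^\alpha\bar\zeta^\beta)=\partial^\beta\circ\zeta^\alpha .$$
We call a pair of symbols $(w,b)$ a *Bergman pair* if, at every $x$,
$$\mathsf N(b_xe^{\Phi})\,\mathsf T(w_xe^{-\Phi})=g(x).\tag{2.1}$$
The second factor is invertible, so $w$ determines $b$.

The next lemma is the usual Bergman expansion [Z] in its Fock space form [DLM, HKSX]. We include a proof because we need (2.1). We use two settings.

* (i) $M\subset\mathbb C^n$ is a bounded pseudoconvex domain, $\varphi-c|z|^2$ is plurisubharmonic for some $c>0$, and $w=w_0$ is bounded above and below by positive constants. We consider holomorphic functions $f$ on $M$.
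* (ii) $M=\mathbb P^n$, and $e^{-\varphi}$ represents a positively curved metric on $\mathcal O(1)$. We consider holomorphic sections $f$ of $\mathcal O(k+l)$, with $l$ fixed. The symbol $w$ has finitely many terms, and $|f|^2we^{-k\varphi}dv$ is globally defined.

Let $K_k$ be the reproducing kernel for the norm $\int_M|f|^2we^{-k\varphi}dv$.

**Lemma 2.1.** *There is a Bergman pair $(w,b)$ such that $K_k(x,x)e^{-k\varphi(x)}\sim k^nb(k,x)$ in $C^\infty_{\rm loc}$. Outside any fixed neighbourhood of $x$, the squared norm of $K_k(\cdot,x)$ is $O(k^{-\infty})K_k(x,x)$.*

*Proof.* All estimates are locally uniform in $x$. Put $\epsilon=k^{-1/2}$ and $z=x+\epsilon A\zeta$. Multiply holomorphic functions by $e^{-kq(\epsilon\zeta)}$ and squared norms by $k^ng(x)$. The measure becomes $a_\epsilon e^{-|\zeta|^2}dv(\zeta)$; call its reproducing kernel $\tilde K$.

Let $a=w_xe^{-\Phi}$, and write $[L]$ for truncation after $\epsilon^L$. On $|\zeta|\le3\epsilon^{-1/4}$, the function $a_\epsilon$ is comparable to $1$, and
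$$a_\epsilon-a^{[L]}=O\big(\epsilon^{L+1}(1+|\zeta|)^{3L+3}\big).$$
Define $c$ by $\mathsf N(c)=\mathsf T(a)^{-1}$. For $|\eta|\le1$, put
$$p(\zeta)=\mathsf N(c^{[L]})e^{\zeta\cdot\bar\eta}=c^{[L]}(\zeta,\bar\eta)e^{\zeta\cdot\bar\eta}.$$
Let $\chi=\chi_0(\epsilon^{1/4}|\zeta-\eta|)$, where $\chi_0$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$.

For holomorphic $f$, integrate by parts using $\bar\zeta_ie^{-|\zeta|^2}=-\partial_ie^{-|\zeta|^2}$. Terms containing derivatives of $\chi$ are $O(\epsilon^\infty)\|f\|$. Therefore
$$\langle\chi p,f\rangle=\int\chi\,\big(\mathsf T(a^{[L]})p\big)\bar f\,e^{-|\zeta|^2}dv+O(\epsilon^{L+1})\|f\|=\overline{f(\eta)}+O(\epsilon^{L+1})\|f\| .$$
The second equality uses $\mathsf T(a)\mathsf N(c)=1$ and the mean value property at $\eta$.

Since $\bar\partial(\chi p)$ has norm $O(\epsilon^\infty)$, Hörmander's estimate shows that $\chi p$ is within $O(\epsilon^\infty)$ of its holomorphic projection. Hence
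$$\|\tilde K(\cdot,\eta)-\chi p\|=O(\epsilon^{L+1}).$$
This proves the decay statement. By the sub-mean value inequality it also gives
$$\tilde K(\eta,\eta)\sim c(\eta,\bar\eta)e^{|\eta|^2}.\tag{2.2}$$

The series $c$ is invariant under $(\epsilon,\zeta)\mapsto(-\epsilon,-\zeta)$, so $b(k,x):=g(x)c(0,0)$ is a symbol. Taking $\eta=0$ in (2.2) gives the asserted expansion in $C^0_{\rm loc}$. Apply that expansion at $x+\epsilon A\eta$ and compare with (2.2). The result is $g(x)c=b_xe^\Phi$, which is (2.1).

Finally, Cauchy's estimates bound each derivative of $K_k(x,x)e^{-k\varphi(x)}$ by a power of $k$. Interpolation then gives the expansion in $C^\infty_{\rm loc}$. ∎

**Proposition 2.2 (duality).** *If $(w,b)$ is a Bergman pair, so is $(\check b,\check w)$.*

*Proof.* The rules $\zeta\mapsto i\zeta$, $\partial\mapsto i\partial$, $\epsilon\mapsto-i\epsilon$ define a $\mathbb C$-linear anti-automorphism of the Weyl algebra. It exchanges $\mathsf N$ and $\mathsf T$, and substitutes $(-i\epsilon,i\zeta,i\bar\zeta)$ for $(\epsilon,\zeta,\bar\zeta)$ in their arguments. This substitution fixes $\epsilon\zeta$ and $\epsilon\bar\zeta$ and changes the sign of $\epsilon^2$. It therefore sends $\Phi$ to $-\Phi$ and $f_x$ to $\check f_x$. Thus (2.1) becomes $\mathsf N(\check w_xe^\Phi)\mathsf T(\check b_xe^{-\Phi})=g(x)$. ∎

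This formal symmetry is in the spirit of Kashiwara's description of $K$ as the microlocal inverse of $\log r$ [Ka], and of Karabegov's dual star products (see [KS]).

The next observation underlies the link between logarithmic terms and Bergman expansions in [LT, EXX1].

**Lemma 2.3.** *Suppose $c_k$ has an asymptotic expansion in descending integer powers of $k$. Suppose $\sum c_ks^k$ is a polynomial in $(1-s)^{-1}$ plus a function smooth up to $s=1$. Then the expansion of $c_k$ is the $k$-th Taylor coefficient of that polar part. In particular, it is a polynomial in $k$.*

*Proof.* Subtract the polar part. If the remaining expansion had a nonzero leading term, a sufficiently high power of $s\partial_s$ would make the remaining sum unbounded as $s\uparrow1$. ∎

**Lemma 2.4.** *Let $(w,b)$ be a Bergman pair with $w=F(z,\varphi,d\varphi)g^\kappa$, where $F>0$ is real analytic. If $b_j\equiv0$ for some $j\ge1$ with $\kappa(j+1)\ne1$, then $\varphi$, $w$ and all coefficients of $b$ are real analytic.*

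*Proof.* Expand $\mathsf T(w_xe^{-\Phi})^{-1}$ in a Neumann series. This expresses $b_j(x)/b_0(x)$ as a polynomial in the Taylor coefficients of $\varphi_3$ of order at most $2j+2$ and those of $w(x+A\zeta)/w(x)$ of order at most $2j$. The coefficients of top order occur only in the linear term of the series.

If $p$ is homogeneous of degree $2l$, then $(\mathsf T(p)1)(0)=\Delta^lp/l!$, where $\Delta=\sum\partial_{\zeta_i}\partial_{\bar\zeta_i}$. Consequently
$$\frac{b_j}{b_0}=\frac{\Delta^{j+1}\varphi}{(j+1)!}-\frac{\Delta^jw}{j!\,w}+\cdots=\frac{1-\kappa(j+1)}{(j+1)!}\,\Delta^{j+1}\varphi+\cdots .$$
The dots denote analytic functions of $x$ and of the derivatives of $\varphi$ of order at most $2j+1$. So $b_j=0$ is an analytic quasilinear elliptic equation for $\varphi$. Smooth solutions of such equations are real analytic [M]. The assertions about $w$ and $b$ follow from their formulas. ∎

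## 3. Polynomial metrics: proof of Theorems A(1) and B(1)

A positively curved metric on $\mathcal O(1)$ corresponds to a function $h>0$ on $\mathbb C^{n+1}\setminus0$ with $h(\lambda Z)=|\lambda|^2h(Z)$. Its dual circle bundle is the boundary of the strictly pseudoconvex domain $\{h<1\}$. In affine charts, $\varphi(z)=\log h(1,z)$.

In both theorems, $P=h^d$ is a polynomial of bidegree $(d,d)$ for some integer $d\geq 1$. We must show that $h$ is a Hermitian form.

Decompose the kernel of $\{h<1\}$ according to the degree of homogeneous polynomials, and put $s=h(Z)$.

* In the Szegő case, use $\mathcal O(k)$ and $w=g$. Then $S$ is a constant multiple of $\sum_kK_k(z,z)e^{-k\varphi}s^k$.
* In the Bergman case, use $\mathcal O(k-n-1)$ and $w=1$. Then $K$ is a constant multiple of $e^{(n+1)\varphi}s^{-n-1}\sum_kkK_k(z,z)e^{-k\varphi}s^k$.

By Lemma 2.3, $k^nb$ is a polynomial in $k$ in the first case, and $k^{n+1}b$ is one in the second. In both cases each $b_jw\,dv$ is a global density on $\mathbb P^n$, because $K_k(z,z)we^{-k\varphi}dv$ is one.

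In the Bergman case, put $W=1$ and $k=dN$. In the Szegő case, put $W=\det(P_{i\bar j})$ and $k=d(N+n+1)$. Euler's identity gives
$$g=h^{-n-1}\det(h_{i\bar j}),\qquad\det(P_{i\bar j})=d^{n+2}h^{(d-1)(n+1)}\det(h_{i\bar j}).$$
So in both cases $we^{k\varphi}$ is a constant multiple of $WP^N$. Here $W$ is a polynomial of some bidegree $(e,e)$, positive away from $0$.

Define densities $\mu_N=k^n\check b\,w\,dv$. Then $N\mu_N$ is a polynomial in $N$, and $N^{-n}\mu_N$ tends to a positive smooth density. Let $\mathcal P_N$ be the space of homogeneous polynomials of degree $e+dN$. For large $N$, give it the squared norm
$$\int_{\mathbb P^n}\frac{|f|^2}{WP^N}\,\mu_N .$$
By Lemma 2.1 and Proposition 2.2, its reproducing kernel satisfies
$$\Pi_N(Z,\bar Z)=WP^N\big(1+O(N^{-\infty})\big),\tag{3.1}$$
with the error estimated in $C^\infty(\mathbb P^n)$.

### Step 1. The reproducing formula is exact

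For $N\ge1$, define an operator on $\mathcal P_N$ by
$$T_Nf(X)=\int_{\mathbb P^n}\frac{W(X,\bar Y)P(X,\bar Y)^N}{W(Y,\bar Y)P(Y,\bar Y)^N}\,f(Y)\,\mu_N(Y).$$
We claim that $T_N$ is the identity.

Let $\mathcal D=Z^\alpha\partial^\beta$ with $|\alpha|=|\beta|$. On $\mathcal P_N$ we have
$$\operatorname{tr}\mathcal D=\delta_{\alpha\beta}\,\alpha!\binom{e+dN+n}{n+|\alpha|},\qquad\operatorname{tr}(\mathcal DT_N)=\int\frac{\mathcal D(WP^N)}{WP^N}\,\mu_N .$$
Both formulas hold for every $N\ge1$, and after multiplication by $N$ both are polynomials in $N$.

For large $N$ we also have $\operatorname{tr}\mathcal D=\int(\mathcal D\Pi_N)(WP^N)^{-1}\mu_N$. By (3.1), the two traces differ by $O(N^{-\infty})$. They are therefore equal for every $N\ge1$.

Now fix $N$. The operators $\mathcal D$ with $|\alpha|=|\beta|=e+dN$ span $\operatorname{End}\mathcal P_N$. Hence $T_N=I$. In particular, $\Pi_N=WP^N$ for large $N$.

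### Step 2. A strict Cauchy–Schwarz inequality

Put
$$\Theta(X,Y)=\frac{|P(X,\bar Y)|^2}{P(X,\bar X)P(Y,\bar Y)} .$$
Thus $-\log\Theta$ is Calabi's diastasis. We claim that $\Theta<1$ at distinct points of $\mathbb P^n$.

Suppose $\Theta(X,Y_0)\ge1$ with $[X]\ne[Y_0]$. On the ball of radius $1/N$ about $[Y_0]$, the function $\Theta(X,\cdot)^N$ is bounded below independently of $N$. The polynomial $W(X,\cdot)$ is nonzero, so its $L^2$ norm on this ball is at least $cN^{-C}$. Since $\Pi_N=WP^N$, this contradicts the decay statement in Lemma 2.1.

### Step 3. The diastasis has only one critical point

Fix $X$, and put $U_X=\{[Y]:P(Y,\bar X)\ne0\}$. Let $q=f/P(\cdot,\bar X)^l$ with $f\in\mathcal P_l$. Applying Step 1 to $qP(\cdot,\bar X)^N$ gives
$$q(X)=\int_{U_X}q(Y)\,\frac{W(X,\bar Y)}{W(Y,\bar Y)}\,\Theta(X,Y)^N\mu_N(Y)\tag{3.2}$$
for all large integers $N$.

On the unit sphere, $|q|\le C\,\Theta(X,\cdot)^{-l/2}$. So $N$ times the difference of the two sides of (3.2) is holomorphic and polynomially bounded for $\operatorname{Re}N>l/2$, and is continuous up to the boundary of this half-plane. By Carlson's theorem it vanishes. Thus (3.2) holds for all integers $N\ge1$ with $l\le2N$.

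Suppose $[Y_0]\in U_X\setminus\{[X]\}$ is a critical point of $\Theta(X,\cdot)$. Normalize $P(X,\bar X)=P(Y_0,\bar Y_0)=1$. Put
$$p=P(Y_0,\bar X),\qquad u(Y)=p\,\frac{P(Y,\bar Y_0)}{P(Y,\bar X)},\qquad\Psi=|p|^{-2}u^2\,\Theta(X,\cdot).$$
Then
$$0<|p|<1,\qquad u(X)=|p|^2,\qquad u(Y_0)=\Psi(Y_0)=1,\qquad|\Psi|=\Theta(Y_0,\cdot).$$

Fix $l_0$ and $f_0\in\mathcal P_{l_0}$. For large $N$, the function $q=f_0\,P(\cdot,\bar Y_0)^{-l_0}u^{2N}$ is admissible in (3.2), with $l=2N$. Dividing by $|p|^{2N}$ gives
$$\int\frac{f_0(Y)\,W(X,\bar Y)}{P(Y,\bar Y_0)^{l_0}\,W(Y,\bar Y)}\,\Psi^N\mu_N=O(|p|^{2N}).\tag{3.3}$$
The function multiplying $\mu_N$ is bounded by $C\,\Theta(Y_0,\cdot)^{N-l_0/2}$. By Step 2, the complement of any neighbourhood of $[Y_0]$ contributes an exponentially small amount.

The point $[Y_0]$ is critical for both $\Theta(X,\cdot)$ and $\Theta(Y_0,\cdot)$. It is therefore critical for $|u|^2$, and so for the holomorphic function $u$. A complex quadratic form can be diagonalized by a unitary transformation. Hence there are affine coordinates $y$ centred at $[Y_0]$ in which
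$$\log\Psi=Q(y)+O(|y|^3),\qquad Q(y)=-|y|^2+i\sum_j\lambda_j\operatorname{Im}(y_j^2),\qquad\lambda_j\ge0 .$$
Let $w_*(\bar y)\ne0$ be the lowest homogeneous part of $W(X,\bar Y)$ in these coordinates. Given a multi-index $\alpha$, choose $l_0$ and $f_0$ so that $f_0=y^\alpha$ in this chart. Rescale $y$ by $N^{-1/2}$ in (3.3) and multiply by $N^{(|\alpha|+\deg w_*)/2}$. Dominated convergence gives
$$\int_{\mathbb C^n}y^\alpha\,w_*(\bar y)\,e^{Q(y)}dv=0\qquad\text{for every }\alpha.\tag{3.4}$$

On the other hand,
$$\int e^{\xi\cdot y+\eta\cdot\bar y+Q(y)}dv=\prod_j(1+\lambda_j^2)^{-1/2}\exp\frac{\xi_j\eta_j+\frac12\lambda_j(\eta_j^2-\xi_j^2)}{1+\lambda_j^2}.$$
Apply $w_*(\partial_\eta)$ at $\eta=0$. The left side vanishes by (3.4). The right side is a nonvanishing exponential times a polynomial in $\xi$ whose top-degree part is $w_*\big((\xi_j/(1+\lambda_j^2))_j\big)\ne0$. This is a contradiction.

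### Step 4. Conclusion

The function $-\log\Theta(X,\cdot)$ is proper on $U_X$, and its only critical point is the nondegenerate minimum $[X]$. Hence $U_X$ is contractible.

The affine hypersurface $\{Y\in\mathbb C^{n+1}:P(Y,\bar X)=1\}$ is a $d$-sheeted covering of $U_X$, so it has $d$ connected components. Since it has degree $d$, these components are hyperplanes. They are disjoint, hence parallel. Thus $P(\cdot,\bar X)$ is the $d$-th power of a linear form.

It follows that the local polarization $P(Y,\bar X)^{1/d}$ of $h$ is linear in $Y$, for every $X\neq0$. So $h_{ij}=0$, and by conjugation $h_{\bar i\bar j}=0$. The matrix $(h_{i\bar j})$ is therefore constant, and Euler's identity gives $h=\sum h_{i\bar j}Z_i\bar Z_j$. This proves Theorems A(1) and B(1). ∎

## 4. Hartogs domains

Let $\Omega$ be a complete quasi-circular Hartogs domain. Put $D=\{z:(z,0)\in\Omega\}$, $u=|t|^2$, and $\delta_\lambda z=(\lambda^{a_i}z_i)_i$.

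### 4.1. Geometry

Choose $r$ invariant under both circle actions. The orbit of either $\mathbb C^*$-action through a boundary point that it does not fix is transverse to $\partial\Omega$. Indeed, $r$ restricted to the orbit depends only on $\log|\lambda|$ and is nonnegative for $|\lambda|\le1$. If its first derivative vanished at $|\lambda|=1$, strict pseudoconvexity would make its second derivative negative, which is impossible.

By Whitney's theorem on even functions, $r$ is a smooth function of $(z,u)$. On $\partial\Omega$ we have $r_u<0$. This follows from transversality where $t\ne0$, and from the Levi form in the direction $\partial_t$ where $t=0$. Consequently
$$\Omega=\{z\in D,\ |t|^2<\rho(z)\},$$
where $\rho\in C^\infty(\overline D)$ is a defining function of the strictly pseudoconvex domain $D$.

Put $\varphi=-\log\rho$. The Levi form of $|t|^2-\rho$ on complex tangent vectors is $\rho\,\partial\bar\partial\varphi$, evaluated on their $z$-components. So $\varphi-c|z|^2$ is plurisubharmonic for some $c>0$.

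For $z\ne0$, the function $\tau\mapsto\varphi(\delta_{e^\tau}z)$ is strictly convex and has the finite limit $\varphi(0)$ at $-\infty$. Its derivative is therefore positive. Thus $\varphi$ is an exhaustion of $D$ with no critical point other than $0$.

By invariance, the Taylor series of $\varphi$ at $0$ contains only monomials $z^\alpha\bar z^\beta$ with $a\cdot\alpha=a\cdot\beta$. After rescaling $t$ and making a linear change of $z$ that preserves the weights, we may assume
$$\varphi=|z|^2+O(|z|^3).$$

### 4.2. The kernels

We treat three weights together:
$$w=1,\qquad w=J[\rho]^{1/(n+2)},\qquad w=\frac{J[\rho]}{(\rho-z\cdot\partial\rho)^{n+1}} .\tag{4.1}$$
The third is used only when all $a_i=1$. Each weight is invariant, smooth and positive on $\overline D$.

Note that $J[\rho-|t|^2]=J[\rho]=\rho^{n+1}g$. For the second weight, $w\,dv\,d(\arg t)$ is therefore Fefferman's measure, up to a constant. For the third it is the Lu–Tian measure, up to a constant. Indeed, with $r=\rho-|t|^2$, the contact form $i\partial r$ has volume proportional to $J[\rho]\,dv\,d(\arg t)$. Normalizing this form on the generator of the diagonal circle action divides it by $\rho-z\cdot\partial\rho$.

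Let $K_k$ be the Bergman kernel of $(D,w\rho^kdv)$, and put
$$\mathcal S(z,u)=\sum_{k\ge0}K_k(z,z)u^k .$$
Expand holomorphic functions in powers of $t$, as in the Forelli–Rudin construction [L]. Up to constants, $\mathcal S$ is the Szegő kernel for the measure $w\,dv\,d(\arg t)$, and for $w=1$ the function $\partial_u\mathcal S$ is the Bergman kernel of $\Omega$.

Assume that the Bergman kernel is log-free in the first case of (4.1), and that the Szegő kernel is log-free in the other two. Then $(\rho-u)^{n+2}\partial_u\mathcal S$ is smooth in $(z,u)$ up to the boundary and positive where $u=\rho$. Taylor expansion in $u$ gives
$$\partial_u\mathcal S=\sum_{j=-1}^n\frac{(j+1)!\,c_j(z)}{(\rho-u)^{j+2}}+\text{smooth},$$
with invariant $c_j\in C^\infty(\overline D)$ and $c_n>0$ on $\overline D$.

Lemma 2.3 now identifies the symbol $b$ of Lemma 2.1. For all complex $\nu\ne0$,
$$\mathcal K_\nu:=\nu^nb(\nu)\rho^{-\nu}=\sum_{j=-1}^n\frac{\Gamma(\nu+j+1)}{\Gamma(\nu+1)}\,c_j\,\rho^{-\nu-j-1}=\Gamma(-\nu)\sum_{j=-1}^n(-1)^jc_j\,\frac{\rho^{-\nu-j-1}}{\Gamma(-\nu-j)} .\tag{4.2}$$
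The ratios of Gamma functions here are rational functions of $\nu$. In particular, $b_j=0$ for $j\ge n+2$. Apply Lemma 2.4 with $j=n+2$ and with $\kappa=0$, $1/(n+2)$ or $1$. It shows that $\rho$, $w$ and the coefficients of $b$ are real analytic in $D$.

### 4.3. Exact identities

**Lemma 4.1.** *Let $F_j$, for $j$ in a finite subset of $\mathbb Z$, be real-analytic functions on $D$ bounded by a power of $1/\rho$. Put $I(s)=\sum_js^j\int_DF_j\rho^s\,dv$. If $I(s)=c+O(s^{-\infty})$ as $s\to+\infty$, then $I(s)=c$ for all large $\operatorname{Re}s$.*

*Proof.* The function $V_j(\tau)=\int_{\varphi<\tau}F_j\,dv$ grows at most exponentially and is real analytic on $[0,\infty)$. For $\tau>0$, analyticity holds because $\varphi$ is a proper analytic submersion on $D\setminus0$. At $\tau=0$ it follows from the analytic Morse lemma, since the real dimension is even.

We have $\int F_j\rho^sdv=s\int_0^\infty V_je^{-s\tau}d\tau$. For large $L$, the function $s^{-L}(I(s)-c)$ is thus the Laplace transform of a sum of iterated primitives of the $V_j$ and a monomial. This sum is real analytic on $[0,\infty)$. By Watson's lemma its Taylor series at $0$ vanishes, so it vanishes identically. ∎

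For an invariant function $f$ and $m\ge0$, define finite matrices, indexed by the multi-indices with $a\cdot\alpha=a\cdot\beta=m$, by
$$C_m(f)_{\alpha\beta}=\frac{\partial^\alpha\bar\partial^\beta f(0)}{\alpha!\,\beta!},\qquad G_m(f)_{\alpha\beta}=\int_D\bar z^\alpha z^\beta f\,dv .$$
Recall that for $F\in C^\infty(\overline D)$, the function $\Gamma(s)^{-1}\int_DF\rho^{s-1}dv$ extends to an entire function of $s$. Its value at $s=-l$, $l=0,1,\dots$, is $(-\partial_u)^l$ at $u=0$ of the density of the push-forward of $F\,dv$ under $u=\rho$. Hence
$$E_m(\nu)=\sum_{j=-1}^n\frac{(-1)^{n-j}}{\Gamma(-\nu-j)}\,G_m\big(c_j\rho^{-\nu-j-1}\big)$$
is an entire matrix function of $\nu$.

**Proposition 4.2.** *As identities of meromorphic functions of $\nu$,*
$$\mathcal K_\nu(0)\int_Dw\rho^\nu dv=1,\tag{4.3}$$
$$C_m(w\rho^\nu)\,E_m(\nu)=\frac{I}{\Gamma(-\nu)}\qquad(m\ge0).\tag{4.4}$$

*Proof.* Let $a',c'\in\mathbb C[\zeta,\bar\zeta][[\epsilon]]$. Write $c'e^{|\zeta|^2}=\sum c'_{\alpha\beta}\zeta^\alpha\bar\zeta^\beta$ and $a'_{\beta\gamma}=\int\bar\zeta^\beta\zeta^\gamma a'e^{-|\zeta|^2}dv$. From the definitions,
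$$\mathsf T(a')\zeta^\gamma=\sum_\beta a'_{\beta\gamma}\frac{\zeta^\beta}{\beta!},\qquad\mathsf N(c')\frac{\zeta^\beta}{\beta!}=\sum_\alpha c'_{\alpha\beta}\zeta^\alpha .$$
Apply this to (2.1) at $x=0$, where $A=I$ and $q=0$. By invariance, the resulting matrix identity splits into the finite blocks indexed by $m$. Undoing the substitution $z=\epsilon\zeta$ and using Laplace's method, we obtain
$$C_m(\mathcal K_k)\,G_m(w\rho^k)=I+O(k^{-\infty}).$$
By Proposition 2.2, the same argument applies to the pair $(\check b,w)$. It gives
$$C_m(w\rho^{-k})\,G_m\big((-1)^n\mathcal K_{-k}\big)=I+O(k^{-\infty}).$$
The entries of both matrices $C_m$ are Laurent polynomials in $k$. So Lemma 4.1 applies to each entry of each product, and both errors are zero. The first identity with $m=0$ is (4.3). The second is (4.4), by (4.2). ∎

**Proposition 4.3.** *The functions $w$ and $\rho$ are polynomials in $(z,\bar z)$.*

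*Proof.* Fix an integer $N\ge0$. We first show that $E_m(N)$ is positive definite for large $m$.

Parametrize a collar of $\partial D$ by $z=\delta_{e^{-\tau(y,u)}}y$, where $y\in\partial D$ and $u=\rho(z)$. Then $\tau(y,0)=0$, and $\tau_u>0$ by transversality. Write $dv=\gamma(y,u)\,du\,d\sigma(y)$, where $\gamma>0$ and $d\sigma$ is surface measure.

A holomorphic polynomial $f$ of weight $m$ satisfies $|f(z)|^2=e^{-2m\tau}|f(y)|^2$. The value of the Hermitian form $E_m(N)$ on $f$ is therefore
$$\int_{\partial D}|f|^2\Big(c_n\gamma\,(2m\tau_u)^{N+n}+O(m^{N+n-1})\Big)d\sigma ,$$
with an error uniform in $y$ and independent of $f$. When $N=0$, the term $j=-1$ is an interior integral. It is $O(\int_{\partial D}|f|^2d\sigma)$, uniformly in $m$, and is included in the error. This proves positivity for large $m$.

The right side of (4.4) vanishes at $\nu=N$. Hence $C_m(w\rho^N)=0$ for large $m$. Since $w\rho^N$ is invariant and real analytic, it is a polynomial.

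The cases $N=0,1$ show that $w$ is a polynomial and $\rho$ is rational. Every power of the reduced denominator of $\rho$ divides $w$, so that denominator is constant. ∎

### 4.4. Proof of Theorem A(2)

Here $w=1$. For $m\ge1$ we have $C_m(\rho^0)=0$. So
$$Q_m(\nu)=-C_m(\rho^\nu)/\nu$$
is a matrix polynomial, Hermitian for real $\nu$. By (4.4),
$$Q_m(\nu)E_m(\nu)=\frac{I}{\Gamma(1-\nu)} .$$
Thus $Q_m(\nu)$ is invertible for every real $\nu<1$.

By (4.2), $(-1)^n\mathcal K_\nu>0$ on $D$ when $\nu$ is sufficiently negative. For such $\nu$, the matrices $E_m(\nu)$ and $Q_m(\nu)$ are positive definite. By continuity, $Q_m(\nu)$ is positive definite for all $\nu<1$. Letting $\nu\uparrow1$ gives
$$-C_m(\rho)\ge0\qquad(m\ge1).$$

On the linear monomials of weight $m$, the form $-C_m(\rho)$ is the identity. Completing squares and using Proposition 4.3, we get
$$1-\rho=|F(z)|^2+\sum_{l=1}^L|f_l(z)|^2,\qquad F_i=z_i+p_i(z).\tag{4.5}$$
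Here the $p_i$ and $f_l$ are weighted homogeneous holomorphic polynomials vanishing to second order at $0$, and $p_i$ has weight $a_i$. So $p_i$ involves only variables of weight less than $a_i$. Hence $F$ is a triangular polynomial automorphism of $\mathbb C^n$ with Jacobian $1$.

Regard (4.5) as a polynomial on all of $\mathbb C^n$. It is proper, and it has positive derivative along every orbit $\tau\mapsto\delta_{e^\tau}z$ with $z\ne0$. In particular, $D=\{\rho>0\}$, and
$$V(y)=\int_{\{z\in\mathbb C^n:\ 1-\rho(z)<y\}}dv$$
is real analytic on $(0,\infty)$. By (4.5),
$$0\le V(y)\le\frac{y^n}{n!}\quad(y>0),\qquad V(y)\sim\frac{y^n}{n!}\quad(y\downarrow0).\tag{4.6}$$

By (4.3), $\int_D\rho^\nu dv$ is a rational function of $\nu$ that vanishes at infinity. It is also $\Gamma(\nu+1)$ times an entire function, so its poles are simple and lie at negative integers. Therefore
$$\int_0^1u^\nu\,V'(1-u)\,du=\int_D\rho^\nu dv=\sum_{l=1}^{L'}\frac{e_l}{\nu+l}$$
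for some constants $e_l$. Uniqueness of the Mellin transform gives $V'(1-u)=\sum e_lu^{l-1}$ on $(0,1)$. By analyticity, $V$ is a polynomial on all of $(0,\infty)$.

Now (4.6) forces $V(y)=y^n/n!$. If some $f_l$ were nonzero, the upper bound in (4.6) would be strict for some $y$. So all $f_l$ vanish, and
$$\Omega=\{|F(z)|^2+|t|^2<1\}.$$
If all $a_i=1$, then all $p_i$ vanish as well. ∎

### 4.5. Proof of Theorem B(2)

Let $h$ be the function associated with the metric, as at the start of Section 3. Since $\omega$ is invariant, the circle action multiplies $h$ by a positive character. That character is trivial, so $h$ is invariant.

The functions $\lambda\mapsto h(\lambda z,t)$ and $\lambda\mapsto h(z,\lambda t)$ are radial and subharmonic, hence nondecreasing in $|\lambda|$. So $\{h<1\}$ is a complete quasi-circular Hartogs domain with all $a_i=1$. We use the third weight in (4.1).

By Proposition 4.3, $w$ is a nonzero polynomial and $\rho=\sum_{m=0}^d\rho_m$, with $\rho_m$ of bidegree $(m,m)$ and $\rho_d\ne0$. The formula for $w$ reads
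$$w\,\Big(\sum_{m=0}^d(1-m)\rho_m\Big)^{n+1}=J[\rho].$$
The right side has total degree at most $2d(n+1)-2n$. If $d>1$, the left side has total degree at least $2d(n+1)$. Hence $d=1$ and $\rho=1-|z|^2$. ∎

### 4.6. Proof of Theorem C(3)

In a complete Reinhardt domain, any coordinate can play the role of $t$. Put $x_i=|Z_i|^2$. By Proposition 4.3 with the second weight, for each $i$ the boundary satisfies an equation $x_i-\rho^{(i)}(x)=0$, where $\rho^{(i)}$ is a polynomial not involving $x_i$.

These $n+1$ irreducible polynomials vanish on a common real hypersurface, so they are proportional. Every partial derivative of each of them is therefore constant. Thus $\Omega=\{\sum c_i|Z_i|^2<1\}$ with $c_i>0$. ∎

## 5. Counterexamples to the Szegő conjecture

Under a local biholomorphism with Jacobian determinant $\Delta$, Lebesgue measure acquires the factor $|\Delta|^2$ and $J[r]$ acquires the factor $|\Delta|^{-2}$. In dimension three, Fefferman's measure therefore acquires the factor $|\Delta|^{3/2}$.

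### Proof of Theorem C(1)

Put $\zeta_j=\log z_j$ and $x_j=2\operatorname{Re}\zeta_j$. In these coordinates, $\Omega_R$ is a quotient of the tube over the ball $|x|<R$. So its boundary is real analytic and strictly pseudoconvex.

The boundary of the tube is homogeneous under imaginary translations and $O(3)$. Its Fefferman measure is thus a constant multiple of $d\sigma(x)\,d\theta$, where $d\sigma$ is surface measure on $|x|=R$ and $\theta=\operatorname{Im}\zeta$. On $\partial\Omega_R$, Fefferman's measure is consequently a constant multiple of
$$e^{\xi_0\cdot x}\,d\sigma(x)\,d\theta,\qquad\xi_0=\big(\tfrac34,\tfrac34,\tfrac34\big).$$

The Laurent monomials $z^\alpha$, $\alpha\in\mathbb Z^3$, form an orthogonal basis of the Hardy space. Since
$$\int_{|x|=R}e^{\xi\cdot x}d\sigma=4\pi R\,\frac{\sinh R|\xi|}{|\xi|},$$
the Szegő kernel is, up to a positive constant,
$$S=\sum_{\xi\in\xi_0+\mathbb Z^3}\frac{|\xi|\,e^{\xi\cdot x}}{2\sinh R|\xi|}.$$
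Replacing $(2\sinh R|\xi|)^{-1}$ by $e^{-R|\xi|}$ changes this sum by a function that is real analytic for $|x|<3R$.

For $\eta\in\mathbb C^3$ with $|\operatorname{Re}\eta|<R$, polar coordinates and analytic continuation give $\int_{\mathbb R^3}e^{-R|\xi|+\xi\cdot\eta}d\xi=8\pi R\,(R^2-\eta\cdot\eta)^{-2}$. Differentiating in $R$,
$$H(\eta):=\int_{\mathbb R^3}|\xi|\,e^{-R|\xi|+\xi\cdot\eta}d\xi=8\pi\,\frac{3R^2+\eta\cdot\eta}{(R^2-\eta\cdot\eta)^3}.$$
This is $O(|\operatorname{Im}\eta|^{-4})$. So Poisson summation applies, and for $|x|<R$,
$$\sum_{\xi\in\xi_0+\mathbb Z^3}|\xi|\,e^{-R|\xi|+\xi\cdot x}=\sum_{m\in\mathbb Z^3}e^{-2\pi im\cdot\xi_0}H(x+2\pi im).$$

For $\eta=x+2\pi im$ we have $\operatorname{Re}(R^2-\eta\cdot\eta)=R^2-|x|^2+4\pi^2|m|^2$. The terms with $m\ne0$ are therefore holomorphic, and uniformly $O(|m|^{-4})$, on a fixed complex neighbourhood of $\{|x|\le R\}$. We conclude that
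$$S=8\pi\,\frac{3R^2+|x|^2}{(R^2-|x|^2)^3}+\big(\text{a function real analytic on }\overline{\Omega}_R\big).$$
So $S$ is log-free.

It remains to show that the boundary is nowhere spherical. By homogeneity it suffices to check one point. Near $x=(0,0,-R)$, the boundary is
$$2\operatorname{Re}\zeta_3+R=\frac{s}{2R}+\frac{s^2}{8R^3}+O(s^3),\qquad s=q+2|\zeta'|^2+\bar q,$$
where $\zeta'=(\zeta_1,\zeta_2)$ and $q=\zeta_1^2+\zeta_2^2$. There are no cubic terms. Absorb the pluriharmonic terms into $\zeta_3$, and remove the terms of bidegree $(3,1)$ and $(1,3)$ by a cubic change of $\zeta'$. This does not alter the term of bidegree $(2,2)$, which is
$$\frac{4|\zeta'|^4+2|q|^2}{8R^3}.$$
Up to a nonzero factor, the Chern–Moser tensor is the trace-free part of this term [CM]. It is nonzero because $|\zeta'|^2$ does not divide $|q|^2$. ∎

### Proof of Theorem C(2)

For $\gamma\in SL(2,\mathbb C)$, write $e^{\pm y}$, with $y\ge0$, for the eigenvalues of $\gamma\gamma^*$. The domain
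$$G_R=\{\operatorname{tr}\gamma\gamma^*<2\cosh R\}=\{y<R\}$$
has real-analytic strictly pseudoconvex boundary. By polar decomposition, $\overline G_R\cong S^3\times\overline{B^3}$ and $\partial G_R\cong S^3\times S^2$.

The group $SU(2)\times SU(2)$ acts transitively on $\partial G_R$ and preserves the invariant holomorphic volume form of $SL(2,\mathbb C)$. Fefferman's measure relative to that form is therefore invariant. Normalize it to have mass one.

By the Peter–Weyl theorem, the matrix entries of the irreducible representations, taken in unitary bases, form an orthogonal basis of the Hardy space. By Schur orthogonality, the entries of the $k$-dimensional representation have squared norm $\sinh(kR)/(k^2\sinh R)$. Hence
$$S=\frac{\sinh R}{\sinh y}\sum_{k\ge1}k^2\,\frac{\sinh ky}{\sinh kR}.$$
Near $y=R$, the sum differs by a real-analytic function from
$$\sum_{k\geq1}k^2s^k=\frac{s(1+s)}{(1-s)^3},\qquad s=e^{y-R}.$$
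So $S$ is log-free.

Ahern and Rudin [AR] constructed a real-analytic totally real embedding of $SU(2)=S^3$ in $\mathbb C^3$. It extends to a biholomorphism $F$ from a neighbourhood of $SU(2)$ in $SL(2,\mathbb C)$ onto an open subset of $\mathbb C^3$. For small $R$, this neighbourhood contains $\overline G_R$.

Since $\overline G_R$ is simply connected, the Jacobian $\Delta$ of $F$ has a holomorphic power $\Delta^{3/4}$ near $\overline G_R$. The invariant Szegő kernel of $F(G_R)\subset\mathbb C^3$ therefore pulls back to a constant multiple of $|\Delta|^{-3/2}S$. It is log-free.

Finally, suppose $\partial G_R$ were spherical near one point. By homogeneity it would be spherical everywhere. It is compact and simply connected, so its developing map would be a diffeomorphism onto $S^5$. This is impossible for $S^3\times S^2$. ∎

## References

[AR] P. Ahern, W. Rudin, *Totally real embeddings of $S^3$ in $\mathbb C^3$*, Proc. Amer. Math. Soc. 94 (1985).

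[B] L. Boutet de Monvel, *Le noyau de Bergman en dimension 2*, Séminaire EDP, École Polytechnique, 1987–88.

[BC] D. Boichu, G. Cœuré, *Sur le noyau de Bergman des domaines de Reinhardt*, Invent. Math. 72 (1983).

[BS] L. Boutet de Monvel, J. Sjöstrand, *Sur la singularité des noyaux de Bergman et de Szegő*, Astérisque 34–35 (1976).

[CE] S. Curry, P. Ebenfelt, *Bounded strictly pseudoconvex domains in $\mathbb C^2$ with obstruction flat boundary*, arXiv:1803.09053.

[CM] S. S. Chern, J. Moser, *Real hypersurfaces in complex manifolds*, Acta Math. 133 (1974).

[DLM] X. Dai, K. Liu, X. Ma, *On the asymptotic expansion of Bergman kernel*, J. Differential Geom. 72 (2006).

[E] P. Ebenfelt, *The log term in the Bergman and Szegő kernels in strictly pseudoconvex domains in $\mathbb C^2$*, Doc. Math. 23 (2018).

[EXX1] P. Ebenfelt, M. Xiao, H. Xu, *Bergman kernels over polarized Kähler manifolds, Bergman logarithmic flatness, and a question of Lu–Tian*, arXiv preprint, October 2025.

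[EXX2] P. Ebenfelt, M. Xiao, H. Xu, *Szegő kernels and logarithmic flatness of Kähler metrics*, arXiv:2611.27099.

[EXX3] P. Ebenfelt, M. Xiao, H. Xu, *Algebraicity of the Bergman kernel*, arXiv:2007.00234.

[EZ] M. Engliš, G. Zhang, *Ramadanov conjecture and line bundles over compact Hermitian symmetric spaces*, Math. Z. 264 (2010).

[F] C. Fefferman, *The Bergman kernel and biholomorphic mappings of pseudoconvex domains*, Invent. Math. 26 (1974).

[G] C. R. Graham, *Scalar boundary invariants and the Bergman kernel*, Lecture Notes in Math. 1276, Springer, 1987.

[H] K. Hirachi, *The second variation of the Bergman kernel of ellipsoids*, Osaka J. Math. 30 (1993).

[HKN] K. Hirachi, G. Komatsu, N. Nakazawa, *Two methods of determining local invariants in the Szegö kernel*, Lecture Notes in Pure and Appl. Math. 143, Dekker, 1993.

[HKSX] H. Hezari, C. Kelleher, S. Seto, H. Xu, *Asymptotic expansion of the Bergman kernel via perturbation of the Bargmann–Fock model*, J. Geom. Anal. 26 (2016).

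[Ka] M. Kashiwara, *Analyse micro-locale du noyau de Bergman*, Séminaire Goulaouic–Schwartz, 1976–77.

[KS] A. Karabegov, M. Schlichenmaier, *Identification of Berezin–Toeplitz deformation quantization*, J. Reine Angew. Math. 540 (2001).

[L] E. Ligocka, *On the Forelli–Rudin construction and weighted Bergman projections*, Studia Math. 94 (1989).

[LPZ] A. Loi, M. Palmieri, F. Zuddas, *The Szegő log-term and local rigidity of Kähler–Einstein polarizations of compact Hermitian symmetric spaces*, arXiv:2611.12708.

[LS] Z. Lu, Y. Shi, *Local rigidity of Bergman logarithmic flatness on compact Hermitian symmetric spaces*, arXiv:2611.14507.

[LT] Z. Lu, G. Tian, *The log term of the Szegő kernel*, Duke Math. J. 125 (2004).

[M] C. B. Morrey, *On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I*, Amer. J. Math. 80 (1958).

[N] N. Nakazawa, *Asymptotic expansion of the Bergman kernel for strictly pseudoconvex complete Reinhardt domains in $\mathbb C^2$*, Osaka J. Math. 31 (1994).

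[R] I. P. Ramadanov, *A characterization of the balls in $\mathbb C^n$ by means of the Bergman kernel*, C. R. Acad. Bulgare Sci. 34 (1981).

[T] G. Tian, *On a set of polarized Kähler metrics on algebraic manifolds*, J. Differential Geom. 32 (1990).

[Z] S. Zelditch, *Szegő kernels and a theorem of Tian*, Internat. Math. Res. Notices (1998).
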